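\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=16cm,textheight=22cm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\imag}{\mathrm{i}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{Entire functions, Petrenko deviations, and the Carleson--Jones constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Petrenko deviation $\beta(a,f)$ measures how closely a function $f$
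approaches the value $a$ on every large circle. For meromorphic functions of
finite order, the deviations are summable to the power $\frac12$, and this is
sharp. We find the corresponding critical exponent for entire functions. It
is the Carleson--Jones constant $\gamma$ of the coefficient problem for
bounded univalent functions, which satisfies $0.23<\gamma\le0.46$. If $f$ is
entire of finite lower order, then $\sum_a\beta(a,f)^s<+\infty$ for every
$s>\gamma$. Conversely, every positive sequence which is summable to some
power $s<\gamma$ is exactly the sequence of deviations, at arbitrarily
prescribed finite values, of an entire function of finite order. This solves
the inverse problem for the finite deviations, except for sequences whose
exponent of convergence equals $\gamma$. The estimate from above rests on a
random atomization of Riesz measures. The construction iterates a subharmonic
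function built from a nearly extremal conformal mapping.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic notation}
The open disk with center $c$ and radius $r$ is $\D(c,r)$, its closure is
$\bar\D(c,r)$, and $\D:=\D(0,1)$. Area measure is $\diff A$, and
$x^\pm:=\max\{\pm x,0\}$. The Riesz measure of a subharmonic function is
normalized so that $\log|z|$ has unit mass. For an entire function $f$, the
Nevanlinna characteristic is
\[
T(r,f)=\frac1{2\pi}\int_0^{2\pi}\log^+|f(r\e^{\imag\theta})|\,\diff\theta.
\]
The order and the lower order of $f$ are the upper and lower limits of
$\log T(r,f)/\log r$ as $r\to+\infty$. In estimates, $c$ and $C$ denote
positive constants which may change from line to line.

\subsection{Deviations of meromorphic functions}
The \emph{deviation} of a nonconstant meromorphic function $f$ from a value
$a\in\C$ is
\[
\beta(a,f):=\liminf_{r\to+\infty}\frac{1}{T(r,f)}\,
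\max_{|z|=r}\log^+\frac1{|f(z)-a|}.
\]
If the maximum is replaced by the mean, we get the Nevanlinna deficiency
$\delta(a,f)$, so that $\delta(a,f)\le\beta(a,f)$. Deviations were introduced
by Petrenko \cite{Pet1}, \cite{Pet2}. For functions of finite lower order
$\lambda$, he proved that they are bounded by a constant depending only on
$\lambda$, that at most countably many are positive, and that
\begin{equation}
\sum_{a\in\C}\beta(a,f)^s<+\infty
\label{eq-sum}
\end{equation}
for $s>\frac12$. The endpoint $s=\frac12$ was obtained by Eremenko
\cite{Er1}, and no smaller exponent works for all meromorphic functions of
finite order. For these results and the associated inverse problems, see
\cite{Er2} and the survey by Eremenko and Langley appended to \cite{GO}.

\subsection{The case of entire functions}
Much less is known when there are no poles. Arakelyan \cite{Ara} constructed,
for each $\rho>\frac12$, an entire function of order $\rho$ with infinitely
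many deficient values. Eremenko \cite{Er4} disproved Arakelyan's conjecture
on their size by an example with $\delta(a_j,f)\ge c^j$. These examples also
give lower bounds for the deviations, but a geometric lower bound does not
contradict \eqref{eq-sum} for any $s>0$. In the other direction, Lewis and Wu
\cite{LW} showed that the deficiencies of entire functions of finite order
are summable to a power slightly below the meromorphic exponent $\frac13$.

This leaves two questions about the deviations of entire functions of finite
order. For which $s$ must \eqref{eq-sum} hold, and which sequences of
deviations can occur?

\subsection{The Carleson--Jones constant and Littlewood's problem}
Let $\Sigma$ be the class of univalent functions
$\psi(w)=w+\mathrm{O}(1/w)$ in $|w|>1$. The \emph{Carleson--Jones constant}
is the extremal growth rate for the length of the level curves:
\begin{equation}
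\gamma:=\sup_{\psi\in\Sigma}\,\limsup_{R\to1^+}
\frac{\log\int_0^{2\pi}|\psi'(R\e^{\imag\theta})|\,\diff\theta}
{\log\frac1{R-1}}.
\label{eq-gamma}
\end{equation}
It is the value at $1$ of the universal integral means spectrum of $\Sigma$.
Carleson and Jones \cite{CJ} showed that it governs the decay of the
coefficients of bounded univalent functions. The bounds $\gamma>0.23$ and
$\gamma\le0.46$ are due to Beliaev \cite{Bel} and to Hedenmalm and Shimorin
\cite{HS}, respectively.

Littlewood asked how large the area integral of the spherical derivative of
a polynomial can be. After the work of Eremenko and Sodin \cite{ES}, Lewis
and Wu \cite{LW}, and Eremenko \cite{Er3}, the exponent was identified in
\cite{BS}. We need the upper bound.

\begin{thm}{\rm(Beliaev--Smirnov)}
For every $s>\gamma$ there is a constant $C_s$ such that every polynomial $P$
of degree at most $n$, where $n\ge1$, satisfies
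\[
\int_\D\frac{|P'|}{1+|P|^2}\,\diff A\le C_sn^s.
\]
\label{thm-BS}
\end{thm}

\subsection{The inverse problem and the main results}
Our first result says that below the exponent $\gamma$, the deviations can be
prescribed freely.

\begin{thm}
Let $0<s<\gamma$. Let $a_1,a_2,\ldots$ be a finite or infinite sequence of
distinct complex numbers, and let $b_1,b_2,\ldots$ be positive reals.

\smallskip\noindent{\rm(a)} If $\sum_jb_j^s<+\infty$, there exists an entire
function $f$ of finite order with
\begin{equation}
\beta(a_j,f)=b_j\quad\text{for all }j,\qquad
\beta(a,f)=0\quad\text{for all other }a\in\C.
\label{eq-inverse}
\end{equation}

\noindent{\rm(b)} For every $\rho>\frac12$ there is a constant $c(\rho,s)>0$
such that if $b_j\le c(\rho,s)j^{-1/s}$ for all $j$, then \eqref{eq-inverse}
holds for an entire function $f$ of order $\rho$.
\label{thm-inverse}
\end{thm}

The second result shows that $\gamma$ cannot be replaced by a larger number.

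\begin{thm}
Let $f$ be a nonconstant entire function of finite lower order $\lambda$, and
let $s>\gamma$. If $a_1,\ldots,a_k\in\C$ are distinct, then
\[
\min_{1\le j\le k}\beta(a_j,f)\le C(\lambda,s)\,k^{-1/s}.
\]
\label{thm-upper}
\end{thm}

Together, the two theorems give the critical exponent.

\begin{cor}
For $s>\gamma$, the relation \eqref{eq-sum} holds for all nonconstant entire
functions of finite lower order. For $0<s<\gamma$ and $\rho>\frac12$, it
fails for some entire function of order $\rho$.
\end{cor}

For instance, the numbers $j^{-5}$ are the deviations of an entire function
of finite order. The numbers $j^{-2.1}$ are not, although their square roots
are summable.

\begin{rem}
(a) We do not decide whether \eqref{eq-sum} holds at $s=\gamma$, nor the
inverse problem for sequences whose exponent of convergence is exactly
$\gamma$.

\noindent(b) Theorem \ref{thm-BS} rests on the fractal approximation theorems
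for polynomial Julia sets, including work of Binder and Jones; see \cite{BS}.
We use it once, at the end of the proof of Proposition \ref{prop-osc}, and
any admissible exponent in Littlewood's inequality can be substituted there.
Theorem \ref{thm-inverse} uses only the definition \eqref{eq-gamma}.

\noindent(c) The idea that Littlewood's problem and the exceptional values of
entire functions are controlled by the same potential theory comes from
\cite{ES} and \cite{LW}. Iterating a nearly extremal configuration is the
principle of fractal approximation of \cite{CJ}. Placing the exceptional
values in the components where a subharmonic function is negative is a
classical scheme, used also in \cite{Er4}. The main point here is to make
\emph{every} circle meet the extremal number of such components, with no loss
in the exponent.
\end{rem}

\subsection{Structure of the paper}
Section \ref{sec-tools} collects a covering lemma and two known existence
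theorems. Theorem \ref{thm-upper} is proved in Section \ref{sec-above}. In
Section \ref{sec-patterns}, we turn a nearly extremal conformal mapping into
a self-similar subharmonic function. In Section \ref{sec-entire}, we pass
from that function to an entire one and prove Theorem \ref{thm-inverse}.

\section{Tools from potential theory}
\label{sec-tools}

\subsection{Circles which avoid concentrated mass}
Let $\mu$ be a finite positive measure on $\C$, and let $\Lambda>0$. A point
$z$ is \emph{$\Lambda$-regular} if $\mu(\D(z,t))\le\Lambda t$ for all $t>0$.

\begin{lem}
For all $r>0$ outside a set of length at most $10\mu(\C)/\Lambda$, every
point of the circle $|z|=r$ is $\Lambda$-regular.
\label{lem-regular}
\end{lem}

\begin{proof}
Each irregular point is the center of a disk whose radius is less than its
mass divided by $\Lambda$. By Vitali's lemma, there is a disjoint family of
such disks whose fivefold dilates cover all irregular points. The diameters
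of these dilates add up to at most $10\mu(\C)/\Lambda$.
\end{proof}

\subsection{Two existence theorems}
The first is a special case of Theorem 4.4.2 in \cite{Hor}.

\begin{thm}{\rm(H\"ormander)}
Let $\Phi$ be subharmonic on $\C$, and let $h$ be smooth with
$\int_\C|h|^2\e^{-\Phi}\diff A<+\infty$. Then $\bar\partial g=h$ has a
solution with $\int_\C|g|^2\e^{-\Phi}(1+|z|^2)^{-2}\diff A<+\infty$.
\label{thm-Hor}
\end{thm}

The second is from \cite{Yul}.

\begin{thm}{\rm(Yulmukhametov)}
Let $u$ be subharmonic on $\C$ and of finite order. There exist an entire
function $F$ and a union $X$ of disks with finite sum of radii such that
$\log|F(z)|=u(z)+\mathrm{O}(\log|z|)$ as $z\to\infty$ outside $X$.
\label{thm-Yul}
\end{thm}

\section{The estimate from above via random atomization}
\label{sec-above}

\subsection{Oscillation of subharmonic functions on circles}
We replace a Riesz measure by about $1/b$ equal point masses, keeping most of
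the oscillations of size $b$. Stratified sampling along a space-filling
curve, a familiar device in numerical integration, is accurate enough for
this.

\begin{prop}
Let $s>\gamma$ and $0<b\le1$. Let $u\le1$ be subharmonic in $\D(0,8)$.
Suppose that for every $r$ in a subset of $[1,2]$ of length at least
$\frac12$, the circle $|z|=r$ contains $2k$ points in cyclic order at which
$u\ge0$ and $u\le-b$ alternately. Then $k\le C(s)b^{-s}$.
\label{prop-osc}
\end{prop}

\begin{proof}
Choose $\eta>0$ with $(1+\eta)(\gamma+\eta)\le s$, and put
$n:=\lceil b^{-1-\eta}\rceil$. The hypothesis persists if $b$ is decreased, so
we may assume that $b$ is small in terms of $s$.

We have $u\le1$, and $u\ge0$ at some point of $\bar\D(0,2)$. The Green
representation in $\D(0,7)$ and Harnack's inequality then show that the
restriction $\mu$ of the Riesz measure to $\bar\D(0,6)$ has mass at most $C$,
and that $u$ differs from the logarithmic potential of $\mu$ by at most $C$
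in $\D(0,5)$. Add a mass smaller than $1$ at the point $6$ to $n\mu$, so as
to get a measure $\tilde\mu$ of integer mass $N\le Cn$. Then
\begin{equation}
nu(z)=\int\log|z-\zeta|\,\diff\tilde\mu(\zeta)+\re H(z),\qquad
|\re H(z)|\le Cn,\qquad z\in\D(0,5),
\label{eq-riesz}
\end{equation}
with $H$ holomorphic. Apply Lemma \ref{lem-regular} to $\mu$ with a large
absolute constant $\Lambda$. We retain a set $E\subset[1,2]$ of length at
least $\frac14$ for which the circles have the assumed oscillation and
consist of $\Lambda$-regular points.

Let $\Gamma:[0,1]\to[-8,8]^2$ be Hilbert's curve. It is surjective and
H\"older continuous with exponent $\frac12$, and it carries length to
normalized area. Lift $\tilde\mu$ to $[0,1]$ by a Borel section of $\Gamma$.
Cut the lift into $N$ consecutive pieces of unit mass, splitting atoms if
necessary. This gives $\tilde\mu=\mu_1+\cdots+\mu_N$, where $\mu_i$ is a
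probability measure on $S_i:=\Gamma(J_i)$, and the closed intervals $J_i$
have disjoint interiors. The diameter $d_i$ of $S_i$ satisfies
$d_i^2\le C|J_i|$. Therefore
\begin{equation}
\sum_{i:\,S_i\subset\bar\D(z,t)}d_i^2\le Ct^2,\qquad z\in\C,\quad t>0.
\label{eq-packing}
\end{equation}
Choose independent random points $\zeta_i$ with laws $\mu_i$, and put
\[
Y(z):=\sum_{i=1}^N\big(\log|z-\zeta_i|-\E\log|z-\zeta_i|\big).
\]
We claim that
\begin{equation}
\E\,Y(z)^2\le C\log^3n,\qquad |z|\in E.
\label{eq-variance}
\end{equation}

By regularity, $\mu_i(\D(z,t))\le\Lambda nt$ for $t\le1$. Hence
$\E\log^2|z-\zeta_i|\le C\log^2n$. If $\delta_i$ is the distance from $z$ to
$S_i$, we also get $\max\{d_i,\delta_i\}\ge c/n$. Sort the indices into
$\mathrm{O}(\log n)$ classes, according to the dyadic interval $[t,2t)$ which
contains $\max\{d_i,\delta_i\}$. Within a class,
$S_i\subset\bar\D(z,4t)$. An index with $d_i\le\delta_i$ contributes variance
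at most $d_i^2/t^2$, and by \eqref{eq-packing} these contributions add up to
at most $C$. The other indices of the class have $d_i\ge t$, so by
\eqref{eq-packing} there are at most $C$ of them. This proves
\eqref{eq-variance}.

Consider the random holomorphic function
\[
F(z):=\e^{H(z)+nb/2}\prod_{i=1}^N(z-\zeta_i),\qquad z\in\D(0,5).
\]
By \eqref{eq-riesz}, we have $\log|F|=nu+Y+nb/2$ at the regular points, and
$|F|\le\e^{Cn}$ throughout. A Taylor polynomial $P$ of $F$, of a fixed degree
at most $Cn$, therefore satisfies $|P-F|\le\frac14$ on $\bar\D(0,2)$.

Fix $r\in E$, and group the $2k$ points into $k$ consecutive pairs. Since
$nb\ge b^{-\eta}$, Chebyshev's inequality and \eqref{eq-variance} show that
for each pair, with probability at least $\frac12$, we have $|Y|\le nb/4$ at
both points. In that event $|P|\ge2$ at one point and $|P|\le\frac12$ at the
other, so $\arctan|P|$ changes by more than $\frac12$ along the arc between
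them. The $k$ arcs are disjoint, and hence
\[
\E\int_{|z|=r}\frac{|P'|}{1+|P|^2}\,|\diff z|\ge\frac k4,\qquad r\in E.
\]
Integrate over $E$ and apply Theorem \ref{thm-BS} to $P(2z)$. We obtain
$k\le Cn^{\gamma+\eta}\le Cb^{-s}$.
\end{proof}

\subsection{Application to the derivative}

\begin{proof}[Proof of Theorem \ref{thm-upper}]
We may assume that $b:=\min_j\beta(a_j,f)>0$, so that $f$ is transcendental.
By Petrenko's bound on a single deviation, it is enough to treat $k$ larger
than a constant depending on $s$. Put $A:=32^{\lambda+1}$. By the definition
of the lower order, there are $r_\nu\to+\infty$ with
\[
T(32r_\nu,f)\le AT_\nu,\qquad\text{where }T_\nu:=T(r_\nu,f).
\]
Note that $\log r_\nu=\mathrm{o}(T_\nu)$.

For each $j$, the function $f-a_j$ has $\mathrm{O}(T_\nu)$ zeros $z_l$ in
$\D(0,4r_\nu)$. The differentiated Poisson--Jensen formula gives
\[
\bigg|\frac{f'(z)}{f(z)-a_j}\bigg|\le\frac{CT_\nu}{r_\nu}
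+\sum_l\frac{2}{|z-z_l|},\qquad |z|\le2r_\nu.
\]
Discard the radii within distance $r_\nu T_\nu^{-2}$ of some $|z_l|$, for all
$j$. This removes a proportion $\mathrm{o}(1)$ of $[r_\nu,2r_\nu]$, and on
the remaining circles the right-hand side is $\e^{\mathrm{o}(T_\nu)}$. Each
remaining circle thus contains, for each $j$, a point where both $|f-a_j|$
and $|f'|$ are at most $\e^{-(b-\mathrm{o}(1))T_\nu}$.

For large $\nu$ these $k$ points are distinct. Between two consecutive ones,
$f$ changes by at least $\frac12\min_{i\ne j}|a_i-a_j|$. So each intermediate
arc has a point with $|f'|\ge c_0/r_\nu$, where $c_0>0$ depends only on the
values $a_j$. Put
\[
u(z):=\frac{1}{4AT_\nu}\log\frac{r_\nu|f'(r_\nu z)|}{c_0}.
\]
On $\D(0,16r_\nu)$ we have $\log|f|\le3T(32r_\nu,f)$, so Cauchy's estimate
gives $u\le1$ in $\D(0,8)$ for large $\nu$. Proposition \ref{prop-osc} now
applies, with $\min\{1,b/(8A)\}$ in place of $b$. It gives
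$k\le C(s)\max\{1,(8A/b)^s\}$, which is the assertion.
\end{proof}

\section{Subharmonic patterns}
\label{sec-patterns}

\subsection{Patterns and their composition}
Put $\ell(z):=1+\log|z|$. For a closed disk $D=\bar\D(c,r)$, put
$\ell_D(z):=\ell((z-c)/r)$.

\begin{defn}
A \emph{pattern} consists of finitely many disjoint closed disks
$D\subset\D$, called \emph{sockets}, positive \emph{weights} $\kappa_D$, and
a subharmonic function $v$ on $\C$, continuous off the centers of the
sockets, such that

\smallskip\noindent(i) $v=\ell$ in a neighborhood of $\C\setminus\D$;

\noindent(ii) $v=\kappa_D\ell_D$ in a neighborhood of each socket $D$;

\noindent(iii) $v\ge0$ outside the sockets.

\smallskip\noindent A real number $x$ \emph{hits} the disk $\bar\D(c,r)$ if
$|x-\re c|\le r/10$. A family of disks has \emph{multiplicity} $k$ if every
$x\in[-\frac1{10},\frac1{10}]$ hits at least $k$ of them.
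\end{defn}

By the maximum principle, $v\le1$ in $\D$, and so all weights are less than
$1$.

To \emph{plant} a pattern $v'$ in a socket $D=\bar\D(c,r)$ of $v$ means to
replace $v$ on $D$ by $\kappa_Dv'((z-c)/r)$. By (i) and (ii), the result is a
pattern. The socket $D$ is replaced by the copies of the sockets of $v'$,
with their weights multiplied by $\kappa_D$. If we plant a pattern of
multiplicity $k'$ in every socket of a pattern of multiplicity $k$, we get
multiplicity $kk'$.

\begin{lem}
Let finitely many disjoint closed disks $D\subset\bar\D(0,\frac3{10})$ be
given. Suppose that $u$ is subharmonic on $\C$, continuous off their centers
as a function into $[-\infty,+\infty)$, and equal to $\kappa_D\ell_D$ near
each $D$, where $\kappa_D>0$. If $u\le M$ on $\bar\D$, there is a pattern
with these sockets and with weights $\kappa_D/(2M)$.
\label{lem-cap}
\end{lem}

\begin{proof}
Let $\tilde u$ equal $u/(2M)$ on the given disks and $u^+/(2M)$ elsewhere. It
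is subharmonic, because $u>0$ near their boundaries. Let $v$ equal $\tilde u$
for $|z|\le\frac13$, $\max\{\tilde u,\ell\}$ for $\frac13\le|z|\le1$, and
$\ell$ for $|z|\ge1$. These definitions agree near the two circles, since
$\ell<0\le\tilde u$ near the first, and $\tilde u\le\frac12<\ell$ just inside
the second.
\end{proof}

We need two elementary patterns. First, for $|b|\le\frac15$, apply the lemma
to $u=\ell_D$ with $D=\bar\D(b,\frac1{10})$. This gives a pattern with the
single socket $D$, whose weight is bounded below independently of $b$.

Second, for $r>0$ consider the disks
\begin{equation}
D_j:=\bar\D(c_j,r),\qquad c_j:=\frac{jr}{10}+3\imag r\,(j\bmod30),\qquad
j\in\Z,
\label{eq-bricks}
\end{equation}
where $0\le j\bmod30\le29$. Their centers are at least $3r$ apart. Every real
number hits one of these disks with $j$ even and one with $j$ odd. Take
$r=10^{-3}$ and keep the disks with $|j|\le2000$; they lie in
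$\D(0,\frac14)$. Let $G$ be the Green function of the complement of their
union, with pole at infinity. For a large constant $A$, put
\begin{equation}
u:=\ell_{D_j}\ \text{ on }D_j,\qquad
u:=\max\{\ell_{D_j},AG\}\ \text{ on }\D(c_j,\tfrac65r)\setminus D_j,\qquad
u:=AG\ \text{ elsewhere}.
\label{eq-glue}
\end{equation}
Here $A$ is chosen so that $AG>\ell_{D_j}$ on the outer circle of each
annulus. Near the inner circle the opposite inequality holds, as $G$ vanishes
there. So $u$ is subharmonic, and Lemma \ref{lem-cap} gives a pattern, which
we call the \emph{basic pattern}. Its even sockets have multiplicity $1$, and
so do its odd sockets. We write $\kappa_0$ for the common weight.

\subsection{A pattern from a conformal mapping}

\begin{lem}
Let $0<s'<\gamma$. For arbitrarily large integers $n$, there exist a number
$L\ge n^{s'}$ and a pattern with sockets
$\bar\D(c_j,r_j)\subset\bar\D(0,\frac14)$ and weights at least $c/n$, such
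that $r_j\ge cn^{-2}$ and
\begin{equation}
\sum_jr_j=\frac L4,\qquad
\sum_{j:\,\bar\D(c_j,r_j)\subset B}r_j\le L\rad B
\quad\text{for every closed disk }B.
\label{eq-frostman}
\end{equation}
The constant $c$ is absolute.
\label{lem-conformal}
\end{lem}

\begin{proof}
Fix $s''\in(s',\gamma)$, and write $w_j:=2^{1/n}\e^{2\pi\imag j/n}$ for
$1\le j\le n$. By \eqref{eq-gamma} and Koebe's distortion theorem, there is a
$\psi\in\Sigma$ with
\begin{equation}
\frac1n\sum_{j=1}^n|\psi'(w_j)|\ge n^{s''}
\label{eq-long}
\end{equation}
for arbitrarily large $n$. Fix an absolute constant $K$ so large that
\[
h(\zeta):=K\log|\zeta|+\log\bigg|\frac{\zeta-2}{2\zeta-1}\bigg|,\qquad
|\zeta|\ge1,
\]
is nonnegative near the unit circle and at least $1$ on the circle
$|\zeta-2|=\frac12$. Note that $h=0$ on the unit circle and
$h\le K\log|\zeta|$. Define $u(\psi(w)):=h(w^n)$ for $|w|>1$, and $u:=0$ off
the image of $\psi$. Then $u$ is subharmonic on $\C$, and $u\le Cn$ on
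$\bar\D(0,30)$.

The functions $\varphi_j(\zeta):=\psi(\e^{2\pi\imag j/n}\zeta^{1/n})$ are
univalent in $\D(2,1)$, and their images are disjoint subsets of $\D(0,6)$.
Put
\[
c_j:=\varphi_j(2),\qquad d_j:=|\varphi_j'(2)|,\qquad
V_j:=\varphi_j(\D(2,\tfrac12)).
\]
The number $d_j$ is comparable to $|\psi'(w_j)|/n$. The distortion estimate
$|\psi'(w)|\ge1-|w|^{-2}$ gives $d_j\ge cn^{-2}$. By Koebe's theorems,
$\D(c_j,d_j/8)\subset V_j\subset\D(c_j,2d_j)$, and
$u(z)\le\log(|z-c_j|/d_j)+C$ on $V_j$.

Hence there is an absolute constant $\epsilon\in(0,\frac1{20})$ such that,
with $r_j:=\epsilon d_j$ and $D_j:=\bar\D(c_j,r_j)$, we have
$u\le\ell_{D_j}-3$ on $V_j$. Put $\kappa:=1/(2+\log(2/\epsilon))$. On
$\partial V_j$ we have $\kappa\ell_{D_j}<1\le u$, whereas on $\D(c_j,2r_j)$
we have $u\le\min\{\ell_{D_j},0\}\le\kappa\ell_{D_j}$. Replace $u$ on each
$V_j$ by $\max\{u,\kappa\ell_{D_j}\}$. The new function is subharmonic, it
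equals $\kappa\ell_{D_j}$ near $D_j$, and it is still at most $Cn$ on
$\bar\D(0,30)$.

Let $L$ be the maximum of $(\rad B)^{-1}\sum_{D_j\subset B}r_j$ over all
closed disks $B$. By \eqref{eq-long}, $L\ge n^{s'}$ for large $n$. The maximum
is attained at the smallest disk $B_0$ enclosing some subfamily, and $B_0$
has center in $\bar\D(0,6)$ and radius at most $6$. Keep the disks
$D_j\subset B_0$, and apply a similarity taking $B_0$ to
$\bar\D(0,\frac14)$. Then \eqref{eq-frostman} holds by maximality, and Lemma
\ref{lem-cap} supplies the pattern.
\end{proof}

\subsection{The fundamental local construction}
The sockets just obtained are hit many times on average. We now arrange that
every point hits many sockets. The second moment estimate below is the energy
argument from Kaufman's proof of the projection theorem \cite{Kau}.

\begin{prop}
Let $0<s<\gamma$ and $M>0$. There is an integer $k\ge2$ and a pattern of
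multiplicity $k$ all of whose weights are at least $Mk^{-1/s}$.
\label{prop-local}
\end{prop}

\begin{proof}
Fix $s'\in(s,\gamma)$, and take the pattern of Lemma \ref{lem-conformal} with
$n$ large. Let $\theta$ be uniformly distributed in $[0,2\pi]$. Independently,
let $y$ be uniformly distributed in an interval of length $4$ containing
$[-1,1]$. Put
\[
Z:=\#\big\{j:\ |y-\re(\e^{\imag\theta}c_j)|\le r_j/20\big\}.
\]
Then $\E Z=L/160$. Suppose that $i\ne j$ and $r_j\le r_i$. If both indices
are counted, then $|\re(\e^{\imag\theta}(c_i-c_j))|\le r_i/10$, and $y$ lies
in an interval of length $r_j/10$ determined by $\theta$. The probability of
this is at most $Cr_ir_j/|c_i-c_j|$.

The sockets are disjoint, so $|c_i-c_j|\le t$ implies
$\bar\D(c_j,r_j)\subset\bar\D(c_i,2t)$. Summing \eqref{eq-frostman} over the
$\mathrm{O}(\log n)$ dyadic distances, we get
$\sum_{j\ne i}r_j/|c_i-c_j|\le CL\log n$. It follows that
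$\E Z^2\le CL^2\log n$, and the Paley--Zygmund inequality gives
\begin{equation}
\mathbb{P}(Z\ge L/320)\ge\frac{c}{\log n}.
\label{eq-PZ}
\end{equation}

Let $m:=\lceil3\log_2\log n\rceil$. Composing $m$ levels of the basic pattern
gives a pattern of multiplicity $2^m\ge\log^3n$, with weights $\kappa_0^m$
and socket radii $10^{-3m}$. Call its sockets \emph{leaves}. In each leaf,
plant the pattern with the single socket $\bar\D(b,\frac1{10})$. In that
socket, plant the pattern of Lemma \ref{lem-conformal}, rotated by $\theta$.
We choose $b\in[-\frac15,\frac15]$ and $\theta\in[0,2\pi]$ uniformly, with all
choices independent. For large $n$, every final socket has radius at least
$n^{-3}$ and weight at least $c\kappa_0^m/n=n^{-1-\mathrm{o}(1)}$.

Fix $x\in[-\frac1{10},\frac1{10}]$. In the coordinates of a leaf hit by $x$,
the vertical line through $x$ has abscissa $x'\in[-\frac1{10},\frac1{10}]$.
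In the coordinates of the planted copy, its abscissa is $y=10(x'-b)$, which
is distributed as above. By \eqref{eq-PZ} and independence, the following
holds outside an event of probability at most $\exp(-c\log^2n)$: at least
$L/320$ final sockets $\bar\D(c,r)$ satisfy $|x-\re c|\le r/20$.

A union bound gives a choice for which this holds at all points of a net in
$[-\frac1{10},\frac1{10}]$ with spacing at most $n^{-3}/20$. The resulting
pattern has multiplicity $k:=\lceil L/320\rceil\ge n^{s'}/320$. Since $s'>s$,
its weights exceed $Mk^{-1/s}$ when $n$ is large.
\end{proof}

\subsection{Infinite iteration}

\begin{prop}
Let $0<s<\gamma$. There exist a continuous subharmonic function $v$ on $\C$
and countably many disjoint closed disks $D\subset\D$, called \emph{terminal
disks}, with weights $\kappa_D>0$, such that

\smallskip\noindent{\rm(a)} $v=\ell$ near $\C\setminus\D$,
$v=\kappa_D\max\{\ell_D,-1\}$ on each terminal disk, and $v\ge0$ outside the
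terminal disks;

\noindent{\rm(b)} there are pairwise disjoint finite families
$\mathcal F_1,\mathcal F_2,\ldots$ of terminal disks, each of multiplicity
$1$, with $\kappa_D\ge c(s)j^{-1/s}$ for $D\in\mathcal F_j$.
\label{prop-iterate}
\end{prop}

\begin{proof}
Take the pattern of Proposition \ref{prop-local} with $M=1/\kappa_0$, and
plant it in each odd socket of the basic pattern. Call the sockets so created
\emph{continuing}. They have multiplicity $k$ and weights at least
$k^{-1/s}$. The even sockets are the terminal disks of generation $0$.

Put $v_0:=\max\{\ell,-1\}$. Let $v_{m+1}$ be obtained from the pattern just
described by planting the function $v_m$ in the continuing sockets and $v_0$
in the terminal ones. All the $v_m$ are continuous and subharmonic, and they
equal $\ell$ in a fixed neighborhood of $\C\setminus\D$. The finitely many
weights are less than $1$, so the step $v_m\mapsto v_{m+1}$ is a contraction
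in the uniform norm. Let $v$ be the limit.

The terminal disks of generation $m+1$ are the copies, inside the continuing
sockets, of those of generation $m$. At a point which lies in copies of
continuing sockets of every generation, $v=0$. This gives (a).

The terminal disks of generation $m$ have multiplicity $k^m$ and weights at
least $\kappa_0k^{-m/s}$. A minimal cover of an interval by intervals covers
no point more than twice. By removing minimal covers one after another, we
therefore extract $\lceil k^m/2\rceil$ disjoint families of multiplicity $1$
from generation $m$. Enumerate all these families in order of generation. If
$\mathcal F_j$ belongs to generation $m$, then $k^m\le2kj$, and (b) follows.
\end{proof}

\section{The construction of the entire function}
\label{sec-entire}

\subsection{The global subharmonic function}
\label{subsec-global}
Fix $\rho>\frac12$ and $0<s<\gamma$. We work first in a logarithmic
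coordinate $w=t+\imag\theta$, in which circles about the origin become
vertical lines. Choose $\rho'$ and $\sigma$ with
\[
\tfrac12<\rho'<\min\{\rho,1\},\qquad
0<\sigma<\min\Big\{\frac{\pi}{2\rho},\ \pi-\frac{\pi}{2\rho'}\Big\}.
\]
Take all the disks \eqref{eq-bricks}, with $r:=\sigma/200$. They lie in
$|\theta|<\sigma/2$, and the family is invariant under translation by
$\tau:=3r$. We call a function \emph{homogeneous} if this translation
multiplies it by $\e^{\rho\tau}$.

In the strip $|\theta|<\sigma$ with the disks removed, let $G$ be the
integral against harmonic measure of the data $\e^{\rho t}$ on the edges and
$0$ on the circles. It is dominated by the harmonic function
$\e^{\rho t}\cos(\rho\theta)/\cos(\rho\sigma)$. Thus $G$ is positive,
harmonic and homogeneous, and it takes its boundary values continuously.
Replace $G$ by
\[
\max\{G,\ 4\sigma^{-1}\e^{\rho t}(|\theta|-\sigma/2)\}
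\]
for $\sigma/2\le|\theta|\le\sigma$, and use the second expression alone for
$|\theta|\ge\sigma$. This makes $G$ subharmonic on the whole complement of
the disks.

Now glue as in \eqref{eq-glue}, with
$\e^{\rho\tau\lfloor j/30\rfloor}\ell_{D_j}$ in place of $\ell_{D_j}$. By
homogeneity, one constant $A$ serves for all $j$. Finally, plant the function
$v$ of Proposition \ref{prop-iterate} in every $D_j$. We obtain a continuous
homogeneous subharmonic function $H$ on the $w$-plane, which is nonnegative
outside the copies of the terminal disks.

Let $p(w):=\e^{\rho t}\cos(\rho'(|\theta|-\pi))$ where
$\big||\theta|-\pi\big|\le\pi/(2\rho')$, and $p(w):=0$ elsewhere. Since
$\rho'<\rho$, this function is subharmonic. It vanishes near the sets
$|\theta|\le\sigma$ and $|\theta|\ge2\pi$. Choose $\epsilon>0$ so small that
$\epsilon H<p$ near $|\theta|=\pi$, and put
\[
U:=\epsilon H\ \text{ for }|\theta|\le\sigma,\qquad
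U:=\max\{\epsilon H,p\}\ \text{ for }\sigma\le|\theta|\le\pi,\qquad
U:=p\ \text{ for }|\theta|\ge\pi.
\]
Then $U$ is continuous, subharmonic and homogeneous. For an integer $N\ge1$,
define
\[
u(\e^{w/N}):=U(w),\quad|\theta|\le N\pi,\qquad u(0):=0.
\]
The definitions match near the negative real axis. For $N=1$ this follows
from the formula for $p$, and for $N\ge2$ the function vanishes there. So $u$
is continuous and subharmonic on $\C$, and
\begin{equation}
u(qz)=q^{\varrho}u(z),\qquad\text{where}\quad q:=\e^{\tau/N},\quad
\varrho:=N\rho.
\label{eq-homog}
\end{equation}
The mean $m(R)$ of $u^+$ over the circle $|z|=R$ satisfies
\begin{equation}
cR^\varrho/N\le m(R)\le CR^\varrho/N.
\label{eq-mean}
\end{equation}
The constants here and in the next subsection depend only on $\rho$ and $s$.

\subsection{Adjustment of the depths}
\label{subsec-depth}
We call the images in the $z$-plane of the copies of terminal disks
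\emph{cells}. A cell has \emph{label} $j$ if it comes from $\mathcal F_j$.
Modulo $z\mapsto qz$, there are finitely many cells with a given label. Let
$E_j$ be the part of the cells with label $j$ where $u<0$, and put
\begin{equation}
\beta_j^*:=\min_{1\le R\le q}\frac{1}{m(R)}\max_{|z|=R}u^-(z)1_{E_j}(z).
\label{eq-betastar}
\end{equation}
Every real $t$ hits some disk \eqref{eq-bricks}, and hence a copy of a disk
$D\in\mathcal F_j$. On the corresponding vertical line there is a point where
$\ell_D\le1-\log10<-1$. By Proposition \ref{prop-iterate} and
\eqref{eq-mean},
\begin{equation}
\beta_j^*\ge c(\rho,s)\,Nj^{-1/s}.
\label{eq-enough}
\end{equation}

For $0\le d\le1$, replace $\max\{\ell_D,-1\}$ by $\max\{\ell_D,-d\}$ in all
cells with label $j$. This does not change $u^+$ or the other numbers
$\beta_i^*$. The number $\beta_j^*$ depends continuously on $d$ and vanishes
at $d=0$. We make these changes for all labels, and use $d=0$ in the cells
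without a label. The changes converge locally uniformly, since the weights
tend to zero with the generation. They therefore preserve continuity,
subharmonicity and \eqref{eq-homog}. We conclude that the $\beta_j^*$ can be
given any values between $0$ and the right-hand side of \eqref{eq-enough},
and that $\{u<0\}=\bigcup_jE_j$.

\subsection{Passage to an entire function}

\begin{prop}
Let $u$ be as in Subsection \ref{subsec-depth}, and let $a_1,a_2,\ldots$ be
distinct complex numbers. There exists an entire function $f$ of order
$\varrho$ with $\beta(a_j,f)=\beta_j^*$ for all $j$, and $\beta(a,f)=0$ for
all other $a\in\C$.
\label{prop-realize}
\end{prop}

\begin{proof}
By continuity and \eqref{eq-homog}, the oscillation of $u$ over
$\bar\D(z,1)$ is $\mathrm{o}(|z|^\varrho)$ as $z\to\infty$. We use this
repeatedly.

\medskip\noindent{\sc Step I.} \emph{Approximation of the values $a_j$.}
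Fix a smooth cutoff function supported in $\D$ and equal to $1$ on
$\D(0,\frac12)$, and transfer it to each cell. It equals $1$ near the closure
of the part of the cell where $u<0$, and $u\ge0$ on the support of its
gradient. Let $\chi$ be the sum, over all $j$, of $a_j$ times the cutoff
functions of those cells with label $j$ which lie in $|z|>R_j$. We let
$R_j\to+\infty$ so fast that $|\chi|+|\bar\partial\chi|\le|z|$. The sum is
locally finite, so $\chi$ is smooth.

Apply Theorem \ref{thm-Hor} with $h=\bar\partial\chi$ and
$\Phi=2u+3\log(1+|z|^2)$. The function $f_0:=\chi-g$ is entire. The mean
value inequality on disks of radius $1$ gives a nonnegative nondecreasing
function $\phi(R)=\mathrm{o}(R^\varrho)$ such that
\begin{equation}
|f_0(z)|\le\e^{u^+(z)+\phi(|z|)}\ \text{ on }\C,\qquad
|f_0(z)-a_j|\le\e^{u(z)+\phi(|z|)}\ \text{ for large }z\in E_j.
\label{eq-f0}
\end{equation}
For the second estimate, note that $\chi=a_j$ on $\D(z,1)$ when $z\in E_j$ is
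large in terms of $j$.

\medskip\noindent{\sc Step II.} \emph{Making the estimates exact.}
Put
\[
V(R):=\int_1^{\max\{\e R,1\}}\big(\phi(t)+\log^2t\big)\frac{\diff t}{t}.
\]
Then $V(|z|)$ is subharmonic, $V(R)=\mathrm{o}(R^\varrho)$, and
$V(R)\ge\phi(R)+\log^2R$ for $R\ge1$. Let $F$ and $X$ be given by Theorem
\ref{thm-Yul} for $u(z)+V(|z|)$, and put $f:=f_0+F$.

Every large $z$ is the center of a circle of radius at most $1$ which misses
$X$. By the maximum principle, $\log|F|\le u+\mathrm{o}(|z|^\varrho)$
everywhere. Together with \eqref{eq-f0}, this gives
\begin{equation}
\log^+|f|\le u^++\mathrm{o}(|z|^\varrho)\ \text{ on }\C,\qquad
\log|f-a_j|\le u+\mathrm{o}(|z|^\varrho)\ \text{ on }E_j.
\label{eq-upperf}
\end{equation}
Fix $a\in\C$. Suppose that $z\notin X$ is large, and that either $u(z)\ge0$,
or $a=a_j$ and $z\in E_j$. By \eqref{eq-f0} and the choice of $V$, we have
$|f_0(z)-a|\le\frac12|F(z)|$. Hence at such points
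\begin{equation}
\log|f(z)-a|=u(z)+\mathrm{o}(|z|^\varrho).
\label{eq-exact}
\end{equation}
It follows that $T(R,f)=m(R)+\mathrm{o}(R^\varrho)$ when the circle $|z|=R$
misses $X$. The other radii have finite total length, so by monotonicity the
same holds for all $R$. In particular, $f$ has order $\varrho$. From
\eqref{eq-upperf} we also get $\beta(a_j,f)\ge\beta_j^*$.

\medskip\noindent{\sc Step III.} \emph{The reverse inequality.}
Put $u_a:=u^+-u^-1_{E_j}$ if $a=a_j$, and $u_a:=u^+$ if $a$ is none of the
$a_j$. This is a continuous function. We claim that the subharmonic functions
\[
u_\nu(z):=q^{-\nu\varrho}\log|f(q^\nu z)-a|
\]
tend to $u_a$ locally in measure as $\nu\to+\infty$. Outside the sets $E_i$
with $a_i\ne a$, this follows from \eqref{eq-exact}. For $z$ in such a set
$E_i$, we have $f(q^\nu z)\to a_i$ by \eqref{eq-upperf}, so
$u_\nu(z)\to0=u_a(z)$.

The $u_\nu$ are locally uniformly bounded above. By the compactness theorem
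for subharmonic functions, they converge to $u_a$ in $L^1_{\mathrm{loc}}$. In
particular, the restrictions $\mu_\nu$ of their Riesz measures to
$\bar\D(0,q+1)$ have mass bounded by some $M$.

Let $\eta>0$, and let $t_0>0$ be small. For large $\nu$, the area mean of
$u_\nu$ over $\D(z,t_0)$ is at least $u_a(z)-\eta$, uniformly for
$1\le|z|\le q$. If $z$ is $(\eta/t_0)$-regular for $\mu_\nu$, Jensen's
formula gives
\[
u_\nu(z)\ge u_a(z)-\eta-\int_0^{t_0}\mu_\nu(\D(z,t))\frac{\diff t}{t}
\ge u_a(z)-2\eta.
\]
By Lemma \ref{lem-regular}, this holds on the whole circle $|z|=R$ for all
$R\in[1,q]$ outside a set of length at most $10Mt_0/\eta$. Since $t_0$ is at
our disposal, every given subinterval of $[1,q]$ contains such a radius for
all large $\nu$.

If $a=a_j$, let the subinterval shrink to a point where the minimum in
\eqref{eq-betastar} is attained, and let $\eta\to0$. This gives
$\beta(a_j,f)\le\beta_j^*$. For any other $a$ we have $u_a\ge0$, and the same
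argument gives $\beta(a,f)=0$.
\end{proof}

\subsection{The solution of the inverse problem}

\begin{proof}[Proof of Theorem \ref{thm-inverse}]
If the sequence is finite, extend it by new distinct points $a_j$ with
$b_j=0$. For (b), take $N=1$ in Subsection \ref{subsec-global}, and let
$c(\rho,s)$ be the constant in \eqref{eq-enough}. For (a), reorder the
sequence so that $b_j$ is nonincreasing. Then
$b_j\le(\sum_ib_i^s)^{1/s}j^{-1/s}$, so we may take $\rho=1$ and $N$ so large
that $b_j\le c(1,s)Nj^{-1/s}$ for all $j$.

In either case, Subsection \ref{subsec-depth} lets us arrange that
$\beta_j^*=b_j$ for all $j$. Proposition \ref{prop-realize} then gives an
entire function of order $N\rho$ which satisfies \eqref{eq-inverse}.
\end{proof}

\end{document}
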